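\documentclass[12pt,paper=a4,headings=small,parskip=half]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\slope}{sl}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}
\title{\large Invariant Vectors for Theta Lifts and the Kodaira Dimension of Paramodular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be any arithmetic subgroup of $Sp(2g,\IQ)$. We prove that $\Gamma\backslash\IH_g$ is of general type for $g\geq7$. The theorem of Tai, Freitag and Mumford therefore holds for the moduli spaces of abelian varieties with polarizations of every type. Most cases follow from vectors in a quaternary theta lift which vanish at level one but survive at parahoric level. The remaining cases follow from the discriminant of the base locus of the polarization. This discriminant also gives three moduli spaces of general type in genus six.
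\end{abstract}

\section*{Introduction}
Fix a genus $g$ and a polarization type $\delta=(d_1,\dots,d_g)$. The moduli space $\cA_{g,\delta}$ of $\delta$-polarized complex abelian varieties is the quotient of the Siegel upper half space $\IH_g$ by a paramodular group. In the principal case it is of general type for $g\geq7$, by Tai \cite{Tai82}, Freitag \cite{Fr} and Mumford \cite{Mu}. It is unirational for $g=5$ \cite{Do}. For $g=6$ its Kodaira dimension is non-negative \cite{DSS} and, to our knowledge, still undetermined.

For other polarizations Tai \cite{Tai95} has proved general type if $g\geq16$, and also if $g\geq8$ and all $d_i$ are odd sums of two squares; compare \cite{HS}. For $\delta=(1,\dots,1,2)$ the bound $g\geq13$ is due to Gritsenko, see \cite{Ha}. Recent work of Horinaga and Maeda \cite{HM} on quotients of tube domains uses cusp forms of weight below the canonical weight. For $Sp(2g,\IZ)$ with $g\leq11$ there are no such forms \cite{CT}, so they cannot give a bound below $12$ that is valid for all groups. Our question is: \emph{Is the bound $g\geq7$ sufficient for every polarization?} Theorem~\ref{thm:main} says that it is, even for every arithmetic subgroup of $Sp(2g,\IQ)$.

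Our theta series have a parallel in work of R\"osner \cite{Ro}. He studies lifts to $GSp(4)$, among them the theta lift from an anisotropic quaternary space, through the action of a parahoric subgroup and its finite symplectic quotient on invariant vectors. In this way he finds holomorphic forms of level two that have no counterpart at level one. Similar vectors occur in the theta lift from four squares to $Sp(2g)$, now for an arbitrary maximal parahoric subgroup at each prime. The finite quotient at the prime $2$ permutes them, and this action controls their mean order of vanishing at the boundary. Even characteristics alone give a slope slightly above $8$, which is not enough for $g=7$. The gain comes from odd characteristics.

Section~\ref{sec:prelim} reduces the problem to lattices of squarefree level $N$. In Section~\ref{sec:pluri} we show that a modular form of slope less than $g+1$ implies general type. This is Tai's criterion, and we include a proof that covers all groups in question.

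In Section~\ref{sec:theta} we construct forms of slope at most $8(1-4^{-g})$ for every $N>2$. The use of products of theta constants is due to Tai, and the passage to a principal polarization by a tensor product is a variant of Zarhin's trick \cite{Za}.

Section~\ref{sec:disc} treats polarizations of small degree. Mumford used the Andreotti--Mayer divisor, where the theta divisor becomes singular. We use the divisor where the base locus of the polarization becomes singular. To show that it is a divisor, we combine the heat equation argument of \cite{AM} with the Ax--Lindemann theorem. The cases are collected in Section~\ref{sec:kod}. There we also prove that $\cA_{6,\delta}$ is of general type for $\delta=(1,1,1,1,2,2)$, $(1,1,1,1,1,5)$ and $(1,1,1,1,1,6)$.

\section{Preliminaries}\label{sec:prelim}
Let $W$ be a symplectic space over $\IQ$ of dimension $2g\geq4$. A lattice $L\subseteq W$ that is contained in its dual $L^\vee$ is an orthogonal sum of planes $\IZ e_j+\IZ f_j$ with $\langle e_j,f_j\rangle=d_j>0$. We call such a basis \emph{adapted}; no divisibility among the $d_j$ is required. The \emph{level} $N$ is the exponent of $L^\vee/L$, the \emph{degree} is $n=d_1\cdots d_g$, and $r_p$ is the number of $d_j$ divisible by the prime $p$. We write $\Gamma_L=Sp(L)$.

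\begin{Lemma}\label{lem:reduce}
After a positive rescaling of the symplectic form, every arithmetic subgroup of $Sp(W)$ lies in a group $\Gamma_L$ with $N$ squarefree and $r_p\leq g/2$ for all $p$.
\end{Lemma}
\begin{proof}
Choose a stable lattice $L\subseteq L^\vee$. As long as $p^2\mid N$ for some $p$, replace it by the larger integral lattice $L+(N/p)L^\vee$. If now $r_p>g/2$, pass to $L^\vee\cap p^{-1}L$ with the form $p\langle\;,\,\rangle$. This replaces $r_p$ by $g-r_p$ and changes no other $r_{p'}$.
\end{proof}

From now on $L$ is as in the lemma. It is determined by the numbers $r_p$, so for each $p$ we may prescribe which $r_p$ of the $d_j$ are divisible by $p$. In particular, if $g\geq4$ and $d\mid N$, we can arrange $d_1=1$ and $d_2=d$.

An endomorphism $\nu\neq0$ of $W$ is \emph{positive} if it has the matrix $\left(\begin{smallmatrix}0&b\\0&0\end{smallmatrix}\right)$ with $b$ positive semidefinite in some symplectic basis. It is a \emph{ray} if in addition $\nu L\subseteq L$. For $w\in W$ put $\nu_w(x)=\langle w,x\rangle w$.

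\begin{Lemma}\label{lem:rankone}
The rays of rank one are the positive integral multiples of the rays $d\nu_w$, where $w\in L^\vee$ is primitive and $d$ is its order modulo $L$. For each such $w$ there is an adapted basis with $d_1=d$ and $e_1=dw$.
\end{Lemma}
\begin{proof}
The first claim follows from $\langle w,L\rangle=\IZ$. Since $N$ is squarefree, localization at each prime gives $\langle w,L\cap dL^\vee\rangle=\IZ$. Choose $f_1\in L\cap dL^\vee$ with $\langle w,f_1\rangle=1$. The plane spanned by $dw$ and $f_1$ lies in $dL^\vee$, so it splits off.
\end{proof}

We call $d\nu_w$ a ray of \emph{type} $d$.

Let $F\neq0$ be a modular form of weight $k$ for a subgroup of finite index in $\Gamma_L$. For positive $\nu$ expand $F=\sum_Ta(T)\exp(2\pi i\tr(TZ))$ with respect to a basis as above, and put
\[
\ord_\nu F=\min\{\tr(Tb)\mid a(T)\neq0\}.
\]
This is the largest $\mu$ with $F(Z+itb)=O(e^{-2\pi\mu t})$ for $t\to\infty$, locally uniformly in $Z$. Hence it does not depend on the basis. Let $\overline{\ord}_\nu F$ be the mean of $\ord_\nu(F|\gamma)$ over $\gamma\in\Gamma_L$. The \emph{slope} of $F$ is
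\[
\slope(F)=k\big/\inf_\nu\overline{\ord}_\nu F,
\]
where $\nu$ runs through the rays of all ranks. Passing to a power of $F$, or to its norm to $\Gamma_L$, does not increase the slope.

In the principal case only rays of rank one matter, by Barnes and Cohn \cite{BC}. We need the following variant.

\begin{Lemma}\label{lem:BC}
Let $F$ be a modular form for $\Gamma_L$ and $\alpha>0$. Suppose $\ord_\nu F\geq\alpha$ for all rays of rank one and $\ord_{\nu_w}F\geq\alpha/3$ for all $0\neq w\in L^\vee$. Then $\ord_\nu F\geq\alpha$ for all rays.
\end{Lemma}
\begin{proof}
Let $\nu$ have rank $s\geq2$ and image $I$. An index $T$ with $a(T)\neq0$ defines a quadratic form on $I$. Its minimum is at least $\alpha$ on $L\cap I$ and at least $\alpha/3$ on $L^\vee\cap I$. Identify $I$ with its dual by $T$. Then $\nu$ becomes a positive definite operator on $I$ with trace $\tr(Tb)$, which maps the dual lattice of $L^\vee\cap I$ into $L\cap I$. Its determinant is therefore at least the product of the covolumes of $L^\vee\cap I$ and $L\cap I$. With Hermite's constant $\gamma_s$, the inequality of the means gives
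\[
\tr(Tb)\geq s\alpha/(\sqrt3\,\gamma_s).
\]
This is at least $\alpha$, because $\gamma_2=2/\sqrt3$, $\gamma_3=2^{1/3}$ and $\gamma_s\leq1+s/4$.
\end{proof}

A \emph{characteristic} of a symplectic space $\IF_2^{2h}$ is a map $\kappa$ to $\IF_2$ with $\kappa(x+y)=\kappa(x)+\kappa(y)+\langle x,y\rangle$. Its values on a basis can be chosen freely. It is \emph{even} or \emph{odd} according as $\sum_x(-1)^{\kappa(x)}$ is $2^h$ or $-2^h$. The proportion of non-zero vectors with $\kappa(x)=1$ is
\begin{equation}\label{eq:prop}
\frac1{2(1+2^{-h})}\ \text{ for even }\kappa,\qquad \frac1{2(1-2^{-h})}\ \text{ for odd }\kappa.
\end{equation}
The sum of these two numbers is $1/(1-4^{-h})$. Characteristics of a unimodular lattice are those of its reduction modulo $2$.

\section{Pluricanonical Forms}\label{sec:pluri}
A linear map of finite order with eigenvalues $\exp(2\pi ia_j)$, $0\leq a_j<1$, has \emph{age} $\sum a_j$.

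\begin{Lemma}\label{lem:age}
Suppose $g\geq2$ and $\sigma\in Sp(W)$, $\sigma\neq\pm1$, has finite order. At each fixed point in the complex Lagrangian Grassmannian, the age of $\sigma$ on the tangent space is at least $g/6$.
\end{Lemma}
\begin{proof}
The eigenvalues are $\lambda_j\lambda_k$ for $j\leq k$, where $\lambda_1^{\pm1},\dots,\lambda_g^{\pm1}$ are the eigenvalues on $W$. Suppose exactly $\lambda_1,\dots,\lambda_m$ differ from $\pm1$. If $m=0$, the eigenvalue $-1$ occurs at least $g-1$ times.

For $m>0$ consider the family $(\lambda_j^2)_{j\leq m}$ and, for each $k>m$, the family $(\lambda_j\lambda_k)_{j\leq m}$. Each family $(\mu_j)$ omits $1$ and is Galois stable after adjoining the inverses. Hence $\prod_j|1-\mu_j|\geq1$. By concavity,
\[
\log|1-e^{2\pi ia}|\leq\pi\sqrt3\,(a-\tfrac16)\qquad\text{for }0<a<1.
\]
So each family contributes at least $m/6$, and the age is at least $m(g-m+1)/6\geq g/6$.
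\end{proof}

\begin{Prop}[Tai's criterion]\label{prop:crit}
Let $g\geq6$. If there is a modular form $F$ with $\slope(F)<g+1$, then $\Gamma_L\backslash\IH_g$ is of general type.
\end{Prop}
\begin{proof}
We can assume that $F$ is modular for $\Gamma_L$ of weight $k$ and has order at least $\mu$ along every ray, for an integer $\mu>k/(g+1)$. Let $G$ have weight $l((g+1)\mu-k)$ and put $m=l\mu$. We show that $F^lG\,(dZ)^{\otimes m}$ is regular on a smooth projective model, where $dZ=\bigwedge_{j\leq k}dZ_{jk}$. For suitable $l$ the forms $G$ embed the Baily--Borel compactification, so this proves the assertion.

Let $(q,u)$ be coordinates at a general point of a prime divisor $q=0$, and write $q=e^{2\pi i\tau}$. Off the divisor we have a period map $Z(\tau,u)$ with monodromy $\gamma\in\Gamma_L$. By the monodromy theorem $\gamma=\sigma\exp(\nu)$, where $\sigma$ has finite order $c$ and commutes with $\nu$, and $\nu$ is zero or positive. By the nilpotent orbit theorem \cite{Sch}, in a suitable symplectic basis
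\[
Z(\tau,u)=\tau b+Z_0(q^{1/c},u).
\]
Here $Z_0$ is holomorphic at $q=0$, and $\tau b+Z_0(0,u)\in\IH_g$ for large $\operatorname{Im}\tau$. In particular $F^lG$ is bounded. Our form equals $F^lG\,J^m(d\tau\wedge du)^{\otimes m}$, where $J$ is the Jacobian of $Z$, and $J$ is bounded. We have to show $F^lG\,J^m=O(q^m)$.

Suppose $\sigma=\pm1$. If $\nu\neq0$, then $\nu$ is a ray and $F^l=O(q^m)$. If $\nu=0$, then $Z$ is holomorphic in $q$ and $J=O(q)$.

Suppose $\sigma\neq\pm1$. The substitution $\tau\mapsto\tau+1$ sends $Z_0$ to $\sigma Z_0$. Near the fixed point $Z_0(0,0)$ choose coordinates $y_j$ which $\sigma$ multiplies by $\exp(2\pi ia_j)$. Up to a unit, $J$ is the determinant whose $j$-th row consists of $dy_j(b+\partial_\tau Z_0)$ and the $dy_j(\partial_uZ_0)$. The vector field $b$ is $\sigma$-invariant. Hence $\tau\mapsto\tau+1$ multiplies this row by $\exp(2\pi ia_j)$, and the row is $O(q^{a_j})$. Lemma~\ref{lem:age} gives $J=O(q)$.
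\end{proof}

\section{The Anisotropic Theta Lift}\label{sec:theta}
In this section $g\geq7$. Let $V=\IQ(i)^2$ with the standard Euclidean form $(\;,\,)$, and let $\Lambda=\IZ[i]^2\cong\IZ^4$ with its standard basis $\varepsilon_1,\dots,\varepsilon_4$. Put $\Lambda_2=(1+i)\Lambda$. An odd prime $p$ is a sum of four squares, at least two of them non-zero. So we can fix $\alpha,\beta\in\IZ[i]$ with
\begin{equation}\label{eq:foursq}
p=|\alpha|^2+|\beta|^2,\qquad \operatorname{Re}\alpha\cdot\operatorname{Im}\alpha\neq0,
\end{equation}
and put $\Lambda_p=\IZ[i](\alpha,\beta)+\IZ[i](-\bar\beta,\bar\alpha)$. For squarefree $d$ let $\Lambda_d=\Lambda\cap\bigcap_{p\mid d}\Lambda_p$. With the form $d^{-1}(\;,\,)$ this lattice is positive definite and unimodular of rank four. It therefore has an orthogonal basis of vectors of norm $d$. The symplectic lattice
\[
\cL=\bigoplus_{j=1}^g(\IZ e_j+\IZ f_j)\otimes d_j^{-1}\Lambda_{d_j}\subseteq W\otimes V
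\]
is unimodular. Locally at $p$ it equals $L\otimes\Lambda+L^\vee\otimes\Lambda_p$. Hence it is independent of the adapted basis and stable under $\Gamma_L$.

We obtain a homomorphism $\Gamma_L\to Sp(\cL)$ and an equivariant map $\IH_g\to\IH_{4g}$. For a characteristic $\kappa$ of $\cL$ let $\theta_\kappa$ be the pull-back of the corresponding theta constant. It is a theta series of weight $2$ for the pair $Sp(W)\times O(V)$. At each odd prime its Schwartz function is the vector attached to $\cL\otimes\IZ_p$, which is fixed by the parahoric subgroup $Sp(L\otimes\IZ_p)$. By the transformation formula \cite{Ig}, $\Gamma_L$ permutes the forms $\theta_\kappa^8$ as it permutes the characteristics.

Let $v_{j1},\dots,v_{j4}$ be an orthogonal basis of $\Lambda_{d_j}$. It splits $\cL$ into $4g$ hyperbolic planes, indexed by the pairs $(j,k)$. After rescaling the entries of $Z$, the period matrix of $\cL$ has the entries $Z_{jj'}(v_{jk},v_{j'k'})$. Thus for diagonal $Z$ the series $\theta_\kappa$ is a product of $4g$ Jacobi theta constants. Its derivatives in $Z_{12}$ at such a point are found, up to non-zero constants, by applying powers of
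\begin{equation}\label{eq:deriv}
\sum_{k,l}(v_{1k},v_{2l})\,\partial_{1k}\partial_{2l}
\end{equation}
to the product of the $4g$ Jacobi theta functions at the origin. Here $\partial_{jk}$ differentiates the elliptic variable of the factor $(j,k)$.

Let $\nu$ be a ray of rank $s$ with image $I$. Put $Y=\cL\cap(I\otimes V)$ and $X=\cL/Y^\perp$. Then $X$ is dual to $Y$ and carries the positive definite integral form $B(x)=\langle\nu x,x\rangle$ of rank $4s$. The restriction of $\kappa$ to $Y$ is linear, so it is a class $\xi\in X/2X$. The defining series of a theta constant shows
\begin{equation}\label{eq:ordtheta}
\ord_\nu\theta_\kappa^8\geq m_\nu(\kappa):=\min_{x\in\xi}B(x).
\end{equation}
Since $\theta_\kappa^8$ has weight $16$, we want the mean of $m_\nu$ over the orbit of $\kappa$ to exceed $2$.

\subsection{Invariant Vectors for Odd Level}
\begin{Prop}\label{prop:odd}
For odd $N>1$ there is $\kappa$ with $\theta_\kappa\neq0$ and $\slope(\theta_\kappa^8)\leq8(1-4^{-g})$.
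\end{Prop}
\begin{proof}
We have $\cL/2\cL=L/2L\otimes\Lambda/2\Lambda$, and $\Gamma_L$ maps onto $Sp(L/2L)$ by strong approximation. The space $\Lambda/2\Lambda$ has exactly two orthonormal bases, namely $\{\varepsilon_k\}$ and $\{\varepsilon_k+(1,1,1,1)\}$.

Arrange $d_1=1$ and $d_2=p$ for a prime $p\mid N$. Take $v_{1k}=\varepsilon_k$, and number the $v_{2l}$ so that $v_{2l}$ reduces to $\varepsilon_l$ or to $\varepsilon_l+(1,1,1,1)$. Since $p$ is not a square, there are $k\neq l$ with $(\varepsilon_k,v_{2l})\neq0$. Define $\kappa$ by
\begin{gather*}
\kappa(e_1\otimes v)=\kappa(f_1\otimes v)=(v,\varepsilon_k),\qquad
\kappa(e_2\otimes v)=\kappa(f_2\otimes v)=(v,v_{2l}),\\
\kappa(f_j\otimes v)=(v,\varepsilon_{j-2})\quad\text{for }j=3,4,5,
\end{gather*}
and by zero on all other $e_j\otimes v$ and $f_j\otimes v$. Exactly the planes $(1,k)$ and $(2,l)$ are odd. So exactly one term of \eqref{eq:deriv} contributes, and $\partial\theta_\kappa/\partial Z_{12}\neq0$.

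For $v$ of odd norm, $\kappa_v(u)=\kappa(u\otimes v)$ is a characteristic of $L/2L$ of parity $(v,\varepsilon_k+v_{2l})$. The vector $\varepsilon_k+v_{2l}$ has exactly two odd coordinates. Hence each orthonormal basis gives two even and two odd $\kappa_v$.

Let $\nu=d\nu_w$ be a ray of type $d$. By Lemma~\ref{lem:rankone} we have $Y=w\otimes\Lambda_d$ and $X\cong\IZ^4$. So $m_\nu(\kappa)$ is the number of $v$ in an orthogonal basis of $\Lambda_d$ with $\kappa_v(w)=1$. By \eqref{eq:prop} its mean is $2/(1-4^{-g})$.

Now let $\nu$ have rank $s\geq2$. The class $\xi$ is given by the values of the four $\kappa_{\varepsilon_j}$ on a basis $u_1,\dots,u_s$ of $(L\cap I)/2(L\cap I)$. Averaging over $\Gamma_L$ amounts to choosing a linearly independent isotropic tuple $(u_j)$ uniformly at random. The differences of the $\kappa_{\varepsilon_j}$ are pairings with vectors that span a subspace $R\subseteq L/2L$. Evaluation at $f_3,f_4,f_5$ shows $\dim R=3$. Call a tuple \emph{good} if its span meets $R$ only in zero. This fails with probability less than $7\cdot2^{-g}\leq7/128$.

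Suppose $U=\langle u_1,\dots,u_j\rangle$ meets $R$ only in zero. We count the $u\in U^\perp$ with four prescribed values by character sums. The eight sums of an odd number of the $\kappa_{\varepsilon_1},\dots,\kappa_{\varepsilon_4}$ give Gauss sums of modulus $0$ or $2^g$. The seven non-empty sums of an even number give zero. So there are at most $2^{2g-j-4}+2^{g-1}$ such $u$. Since $u_{j+1}$ is uniform in $U^\perp\setminus U$, it has the prescribed values with probability at most
\[
(2^{-4}+2^{-h-1})/(1-4^{-h}),\qquad h=g-j.
\]
This is less than $1/15$ for $j=0$, less than $1/14$ for $j=1$, and always at most $5/12$.

The lattice $X$ has at most $4s$ pairs $\pm x$ of norm one. Its vectors of norm two form a simply laced root system, so there are at most $4s\max(15,4s-1)\leq32s^2$ such pairs. Every other non-zero class has minimum at least $3$. Hence the mean of $m_\nu$ is at least
\[
3\Bigl(1-\frac7{128}\Bigr)-\frac{3+8s+32s^2}{210}\Bigl(\frac5{12}\Bigr)^{s-2}
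\geq3-\frac{21}{128}-\frac7{10}>2.1.
\]
This exceeds $2/(1-4^{-g})$, and \eqref{eq:ordtheta} gives the assertion.
\end{proof}

For $N=1$ the series $\theta_\kappa$ is a product of four theta constants of genus $g$, and it vanishes as soon as one $\kappa_{\varepsilon_j}$ is odd. So these forms have no counterpart at level one.

\subsection{Invariant Vectors for Even Level}
Let $N$ be even. The symplectic spaces $\bar L^+=L/(L\cap2L^\vee)$ and $\bar L^-=(L^\vee/L)\otimes\IZ_2$ over $\IF_2$ have dimensions $2(g-r_2)$ and $2r_2$. By strong approximation $\Gamma_L$ maps onto $Sp(\bar L^+)\times Sp(\bar L^-)$, the reductive quotient of the parahoric subgroup at $2$. With $\mathfrak o=\IZ_2[i]$ we have
\[
\cL\otimes\IZ_2=\cK\oplus\cK,\qquad \cK=L\otimes\mathfrak o+L^\vee\otimes(1+i)\mathfrak o.
\]
Call a characteristic $\kappa$ of $\cK$ \emph{special} if $\kappa(u\otimes(1+i))=\kappa(w\otimes2)=0$ for all $u\in L$ and $w\in L^\vee$. Then
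\[
\kappa^+(u)=\kappa(u\otimes1),\qquad\kappa^-(w)=\kappa(w\otimes(1+i))
\]
define characteristics of $\bar L^+$ and $\bar L^-$. In an adapted basis one sees that $\kappa\mapsto(\kappa^+,\kappa^-)$ is a bijection onto all pairs of characteristics. It is $\Gamma_L$-equivariant. For a ray with image $I$ let $I^+\subseteq\bar L^+$ and $I^-\subseteq\bar L^-$ be the images of $L\cap I$ and $L^\vee\cap I$. They are isotropic and their dimensions add up to $\dim I$.

\begin{Lemma}\label{lem:cong}
For each ray $\nu$ there is $(u^+,u^-)\in I^+\oplus I^-$ with the following property. If $\kappa=\kappa_1\oplus\kappa_2$ with special $\kappa_1,\kappa_2$, then
\[
m_\nu(\kappa)\equiv2\ell(\kappa)\bmod4,\qquad
\ell(\kappa)=(\kappa_1^++\kappa_2^+)(u^+)+(\kappa_1^-+\kappa_2^-)(u^-).
\]
Moreover $m_\nu(\kappa)=0$ if and only if $\kappa_1^\pm$ and $\kappa_2^\pm$ vanish on $I^\pm$ for both signs.
\end{Lemma}
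\begin{proof}
Over $\IZ_2$ we have $Y=Y'\oplus Y'$ and $X=X'\oplus X'$ with $\mathfrak o$-modules $Y'$ and $X'$, and $B$ is invariant under $i$. The pair $L\cap I\subseteq L^\vee\cap I$ is a direct summand of the pair $L\subseteq L^\vee$ over $\IZ_2$, because $2L^\vee\subseteq L$ there. Hence
\[
Y'=(L\cap I)\otimes\mathfrak o+(L^\vee\cap I)\otimes(1+i)\mathfrak o,\qquad Y'/(1+i)Y'=I^+\oplus I^-.
\]
Each $\kappa_j$ vanishes on $(1+i)Y'$ and induces $(\kappa_j^+,\kappa_j^-)$ on the quotient. This proves the last claim. It also shows that every $x\in\xi$ has the form $(1+i)(x_1,x_2)$, so $B(x)=2B(x_1)+2B(x_2)$. Modulo $2$, the form $B$ is linear on $X'/(1+i)X'$. The pairing $\langle(1+i)x',y'\rangle$ identifies this space with the dual of $I^+\oplus I^-$. So $B$ is evaluation at some $(u^+,u^-)$.
\end{proof}

\begin{Prop}\label{prop:even}
Let $N$ be even.
\begin{enumerate}
\item[(i)] If $N>2$, there is $\kappa$ with $\theta_\kappa\neq0$ and $\slope(\theta_\kappa^8)\leq8(1-4^{-g})$.
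\item[(ii)] If $r_2\geq4$, there is $\kappa$ with $\theta_\kappa\neq0$ and $\slope(\theta_\kappa^8)\leq17/2$.
\end{enumerate}
\end{Prop}
\begin{proof}
For (i) arrange $d_1=1$ and $d_2=2p$ with an odd prime $p$. Take $v_{11}=(1,0)$ and $v_{21}=(1+i)(\alpha,\beta)$ with $\alpha,\beta$ from \eqref{eq:foursq}, and put $v_{12}=iv_{11}$, $v_{22}=iv_{21}$. Let $\kappa$ have the value $1$ on both basis vectors of the planes $(1,1),(1,2),(2,1),(2,2)$, and the value $0$ on all other basis vectors of $\cL$.

Exactly one of $\alpha,\beta$ is divisible by $1+i$. So modulo $2\Lambda$ the vectors $v_{21},v_{22}$ are both congruent to one of $(1+i,0)$ and $(0,1+i)$, and $v_{23},v_{24}$ to the other. It follows that $\kappa=\kappa_1\oplus\kappa_2$ with special $\kappa_j$. For each sign, one of $\kappa_1^\pm,\kappa_2^\pm$ is even and the other is odd.

There are four odd planes. By \eqref{eq:deriv}, the value of $\partial^2\theta_\kappa/\partial Z_{12}^2$ at a diagonal point is a non-zero multiple of
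\[
(v_{11},v_{21})(v_{12},v_{22})+(v_{11},v_{22})(v_{12},v_{21})
=\operatorname{Re}\bigl((1+i)^2\alpha^2\bigr)=-4\operatorname{Re}\alpha\operatorname{Im}\alpha.
\]
Hence $\theta_\kappa\neq0$.

If $\nu$ has rank one, then one of the spaces $I^\pm$ is spanned by a vector $u\neq0$ and the other is zero. By Lemma~\ref{lem:cong}, $m_\nu(\kappa)$ is at least twice the number of $j$ with $\kappa_j^\pm(u)=1$. By \eqref{eq:prop} its mean is at least $2/(1-4^{-g})$.

For rank $s\geq2$ the lemma bounds the mean from below by $2+2P-4P_0$. Here $P$ and $P_0$ are the proportions of the orbit on which $\ell=0$ and $m_\nu=0$, respectively. The two linear forms $\kappa_1^\pm+\kappa_2^\pm$ are independent and uniformly distributed among the non-zero ones, so $P\geq1/3$. An even and an odd characteristic of $\IF_2^{2h}$ have exactly $4^{h-1}$ common zeros. So a random $u\neq0$ is a common zero with probability less than $1/4$. In that case both characteristics descend to $u^\perp/\langle u\rangle$ with unchanged parity. Applying this to two independent vectors gives $P_0<1/16$. The mean therefore exceeds $2.4$, which proves (i).

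For (ii) let $\kappa$ vanish on the basis of $\cL$. Then $\theta_\kappa$ is non-zero at diagonal points, $\kappa_1=\kappa_2$, and both $\kappa_1^\pm$ are even. By Lemma~\ref{lem:cong} all values of $m_\nu$ on the orbit are divisible by $4$. Since $g-r_2\geq r_2\geq4$, a proportion of at least $8/17$ of them is non-zero by \eqref{eq:prop}. So the mean is at least $32/17$.
\end{proof}

\section{The Discriminant of the Base Locus}\label{sec:disc}
Fix an adapted basis and put $\delta=\operatorname{diag}(d_1,\dots,d_g)$. On $A_Z=\IC^g/(Z\IZ^g+\delta\IZ^g)$ the $n$ functions
\[
\vartheta_c(Z,z)=\sum_{x\in\IZ^g+c}\exp(\pi i\,x^tZx+2\pi i\,x^tz),\qquad c\in\delta^{-1}\IZ^g/\IZ^g,
\]
form a basis of the space $H$ of sections of a line bundle that defines the polarization.

\subsection{Generic Smoothness}
\begin{Theorem}[Pila--Tsimerman]\label{thm:PT}
Let $\mathcal Y\subseteq\IH_g$ be the preimage of a proper closed algebraic subset of an arithmetic quotient. Then $\mathcal Y$ contains no open piece of a complex affine line through a Hodge generic point.
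\end{Theorem}
\begin{proof}
By the Ax--Lindemann theorem \cite{PT}, the maximal irreducible algebraic subvarieties of $\mathcal Y$ are weakly special. Since $Sp(2g)$ is almost simple, a weakly special subvariety through a Hodge generic point is a point or all of $\IH_g$.
\end{proof}

\begin{Prop}\label{prop:smooth}
Suppose $n\leq g$. For general $Z$ the differentials $d\vartheta_c$ are linearly independent at every common zero of the $\vartheta_c$ in $A_Z$.
\end{Prop}
\begin{proof}
Otherwise there is an algebraic multisection $z(Z)$ of common zeros at which they are dependent. Filter $H$ by the order of vanishing at $z(Z)$, and work on an open set where the subspaces $H^{\geq j}$ have constant dimension. Leading terms identify $\gr^jH$ with a space of forms of degree $j$.

Let $s=\sum a_c(Z)\vartheta_c$ be a local section of $H^{\geq j}$. Differentiate $s(Z,z(Z)+y)$ in the direction of a symmetric matrix $Q$. By the heat equation,
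\[
s_Q+\tfrac1{4\pi i}Q(\partial)s+\partial_{\dot z}s,\qquad s_Q=\sum(\partial_Qa_c)\vartheta_c,
\]
vanishes to order at least $j$. Thus $s_Q$ lies in $H^{\geq j-2}$, and its term of degree $j-2$ is $-\frac1{4\pi i}Q(\partial)s_j$. In particular $\gr H$ is stable under all second derivatives. Since $\gr^0H=0$, only odd degrees occur, and every element of $\gr H$ is a polynomial in the linear forms in $U=\gr^1H$. By assumption the largest degree $k$ is at least $3$, so $\dim U<n\leq g$.

Consider the map $Z\mapsto H^{\geq k}$ to a Grassmannian of $\IC^n$. Because $\gr^{k-1}H=0$, its derivative in the direction $Q$ vanishes exactly if $Q(\partial)$ kills $\gr^kH$. This derivative is therefore not identically zero, and it depends only on the restriction of $Q$ to $U$. So a suitable coordinate of the map is a non-constant algebraic function $h$ on an arithmetic quotient with $dh\in\Sym^2U$.

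Let $\rho<g$ be the generic rank of the symmetric matrix $dh$. Near a general point there is a homogeneous polynomial $P$ with $P(dh)=0$ whose gradient $P'(dh)$ does not vanish; take a minor of size $\rho+1$ in a suitable basis. Differentiating $P(dh)=0$ shows that $dh$ is constant along the integral curves of the vector field $P'(dh)$. These curves are therefore pieces of affine lines. By Euler's identity $h$ is constant on them. Hodge generic points are dense, so this contradicts Theorem~\ref{thm:PT}.
\end{proof}

\subsection{The Class of the Discriminant}
\begin{Prop}\label{prop:class}
Suppose $n\leq g$. For some $m>0$ there is a non-zero modular form $F_L$ for $\Gamma_L$ of weight $mk_n$ whose order along every ray of type $d$ is at least $m\mu_d$, where
\[
k_n=\frac12+\frac{g-n+1}{g(g+1)},\qquad
\mu_d=\frac d{12}-\Bigl(d-\frac1d\Bigr)\frac{n(g+2)}{24(n+1)g}.
\]
\end{Prop}
\begin{proof}
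Fix a ray of type $d$ and a basis as in Lemma~\ref{lem:rankone}. The parameter of the ray is $q=\exp(2\pi iZ_{11}/d)$. Let $\Gamma'\subseteq\Gamma_L$ be a principal congruence subgroup of sufficiently divisible level $M$. Let $S$ be $\Gamma'\backslash\IH_g$ together with the boundary divisor of this ray. We write $D$ for the divisor with local equation $q$, $E$ for the Hodge bundle, and $\lambda=c_1(E)$.

The universal abelian variety extends to a semistable family $\pi:\mathcal X\to S$ with $\Omega^1_{\mathcal X/S}(\log)=\pi^*E$, see \cite[\S1]{Mu} and \cite[Ch.~VI]{FC}. Its boundary fibres are cycles of $\mathbb P^1$-bundles, glued along abelian varieties of type $(d_2,\dots,d_g)$ with numerically trivial normal bundles. The components are indexed by $u\in M^{-1}\IZ/\IZ$, where $\exp(2\pi iz_1/d)$ has the order of $q^u$. Along the component $u$, the quotient $\vartheta_c/\vartheta_{c'}$ has the order of $q^{\varphi_c(u)-\varphi_{c'}(u)}$ with
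\begin{equation}\label{eq:phi}
\varphi_c(u)=\tfrac d2\operatorname{dist}(u+c_1,\IZ)^2.
\end{equation}
Let $\Theta_c$ be the closure in $\mathcal X$ of the divisor of $\vartheta_c$, and let $x_c$ be its class. In each fibre $\Theta_c$ contains no orbit of the semiabelian group. Its general translate thus meets any given curve properly, so $x_c$ is nef on all fibres.

\emph{Effectivity.} Put $\cF=\bigoplus_c\mathcal O(\Theta_c)$. On the bundle $\mathbb P(\cF)$ of quotient lines, push out the relative logarithmic $1$-jets of $\cF$ along $E\otimes\cF\to E\otimes\mathcal O(1)$. This gives an extension
\[
0\to E\otimes\mathcal O(1)\to\mathcal E\to\cF\to0.
\]
It has rank $g+n$, one more than the dimension of $\mathbb P(\cF)$ over $S$, and it is nef on all fibres. The jet of $(\vartheta_c)_c$ gives a section of $\mathcal E$. Over the interior it vanishes exactly at the linear relations among the $d\vartheta_c$ at common zeros. By Prop.~\ref{prop:smooth} there are none on the general fibre. So the localized top Chern class pushes forward to a divisor $\Delta$ on $S$.

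Each multiplicity of $\Delta$ can be computed over a transversal curve. It is the intersection number of a cone with the zero section of a nef bundle over a projective scheme, and so it is non-negative \cite[Ch.~8]{La}. Pushing $c_{g+n}(\mathcal E)$ down to $\mathcal X$ and then to $S$ gives
\begin{equation}\label{eq:Delta}
[\Delta]=\sum_{(k_c)}\pi_*\prod_cx_c^{k_c}+n\,g!\binom{g-1}{n-1}\lambda.
\end{equation}
The sum is over the $\binom g{n-1}$ tuples of positive integers with $\sum k_c=g+1$.

\emph{Intersection numbers.} Each $\Theta_c$ is the pull-back, under an isogeny of degree $n$, of a torsion translate of the principal theta divisor. The boundary parameter of the principally polarized family is $q^d$. Mumford's formula for the universal theta divisor (\cite[\S\S1--2]{Mu}, see also \cite{GL}) therefore gives
\begin{equation}\label{eq:pure}
\pi_*x_c^{g+1}=n\,(g+1)!\,\bigl(\tfrac12\lambda-\tfrac d{12}D\bigr).
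\end{equation}
The differences $x_c-x_{c'}$ are supported on the boundary. Products with three such factors push forward to zero, because the normal bundles of the double loci are numerically trivial. Expanding to second order around one of the classes, say $x$, we get
\begin{equation}\label{eq:mixed}
\pi_*\prod_{j=0}^gx_{c(j)}=\frac1{g+1}\sum_j\pi_*x_{c(j)}^{g+1}-\frac12\sum_{j<l}\pi_*\bigl(x^{g-1}(x_{c(j)}-x_{c(l)})^2\bigr).
\end{equation}
On a double locus $x$ has degree $(g-1)!\,n/d$. Let $t\in[0,1)$ represent $c_1-c_1'$. By \eqref{eq:phi},
\[
\pi_*\bigl(x^{g-1}(x_c-x_{c'})^2\bigr)=-\frac{(g-1)!\,n}d\int_0^1(\varphi_c'-\varphi_{c'}')^2du\cdot D=-(g-1)!\,nd\,t(1-t)\,D.
\]
The sum of $t(1-t)$ over all pairs $(c,c')$ is $n^2(1-d^{-2})/6$. For $c\neq c'$ the mean of $k_ck_{c'}$ over the tuples in \eqref{eq:Delta} is
\[
\binom{g+2}{n+1}\Big/\binom g{n-1}=\frac{(g+1)(g+2)}{n(n+1)}.
\]
Inserting \eqref{eq:pure} and \eqref{eq:mixed} into \eqref{eq:Delta} now yields
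\[
[\Delta]=n\,(g+1)!\binom g{n-1}\,(k_n\lambda-\mu_dD)\quad\text{in }\operatorname{Pic}(S)\otimes\IQ.
\]

Since $\Delta$ is effective, we obtain a modular form for $\Gamma'$ with the required ratio of order to weight along the chosen ray. Its divisor on $\IH_g$ is a multiple of $\Delta$, which depends only on the family of polarized abelian varieties. By Koecher's principle the form is determined by its weight and divisor up to a constant. So a power is modular for $\Gamma_L$, and the same form serves for all rays of rank one.
\end{proof}

For $n=1$ this is Mumford's class of the Andreotti--Mayer divisor.

\begin{Corollary}\label{cor:small}
If $g\geq6$ and $n\leq g$, then $\slope(F_L)\leq6+\dfrac{12(g-n+1)}{g(g+1)}$.
\end{Corollary}
\begin{proof}
We have $\frac{n(g+2)}{(n+1)g}\leq\frac87$, hence $\mu_d\geq\frac d{28}+\frac1{21d}$. This gives $\mu_d\geq\frac1{12}$ and $\mu_d/d\geq\frac1{36}$ for all $d$. Apply Lemma~\ref{lem:BC} with $\alpha=m/12$.
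\end{proof}

\begin{Corollary}\label{cor:three}
If $g\geq7$, $N=2$ and $r_2=3$, there is a modular form for $\Gamma_L$ of slope at most $63/8$.
\end{Corollary}
\begin{proof}
The group $\Gamma_L$ permutes the $63$ lattices $L'=L+\IZ v$, $0\neq v\in L^\vee/L$, transitively. They have level $2$ and degree $4$. For them Prop.~\ref{prop:class} gives $k_4\leq\frac47$, $\mu_1=\frac1{12}$ and $\mu_2\geq\frac{43}{420}$. Let $F$ be the norm of one $F_{L'}$ to $\Gamma_L$. It has weight $63mk_4$.

A ray of type $1$ for $L$ has type $1$ for every $L'$. So $F$ has order at least $63m/12$ along it. For a ray $2\nu_w$ of type $2$ there are three cases.
\begin{enumerate}
\item[(a)] For the one class $v=w$, it is twice a ray of type $1$ for $L'$.
\item[(b)] For the $30$ other classes with $\langle v,w\rangle\in\IZ$, it has type $2$ for $L'$.
\item[(c)] For the remaining $32$ classes, it is half of the ray $\nu_{2w}$, which has type $1$ for $L'$.
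\end{enumerate}
The order of $F$ is therefore at least $m(18\mu_1+30\mu_2)\geq32m/7$. Since $2\nu_w$ is a ray for every $0\neq w\in L^\vee$, Lemma~\ref{lem:BC} applies with $\alpha=32m/7$. The weight is at most $36m$, so $\slope(F)\leq63/8$.
\end{proof}

\section{The Kodaira Dimension}\label{sec:kod}
\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
lattice $L$ & modular form & bound for the slope & reference\\
\midrule
$N\leq2$, $r_2\leq2$ & $F_L$ & $6+12/(g+1)$ & Cor.~\ref{cor:small}\\
$N=2$, $r_2=3$ & norm of $F_{L'}$ & $63/8$ & Cor.~\ref{cor:three}\\
$N=2$, $r_2\geq4$ & $\theta_\kappa^8$ & $17/2$ & Prop.~\ref{prop:even}(ii)\\
$N>2$ odd & $\theta_\kappa^8$ & $8(1-4^{-g})$ & Prop.~\ref{prop:odd}\\
$N>2$ even & $\theta_\kappa^8$ & $8(1-4^{-g})$ & Prop.~\ref{prop:even}(i)\\
\bottomrule
\end{tabular}
\caption{Modular forms of small slope for $g\geq7$.\label{tab}}
\end{table}

\begin{Theorem}\label{thm:main}
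Let $g\geq7$ and let $\Gamma\subseteq Sp(2g,\IQ)$ be an arithmetic subgroup. Then $\Gamma\backslash\IH_g$ is of general type. In particular $\cA_{g,\delta}$ is of general type for every polarization type $\delta$.
\end{Theorem}
\begin{proof}
By Lemma~\ref{lem:reduce} the variety is a finite cover of some $\Gamma_L\backslash\IH_g$, so it suffices to treat $\Gamma_L$. Table~\ref{tab} contains all cases. In its third line $g\geq2r_2\geq8$. So each bound is less than $g+1$, and Prop.~\ref{prop:crit} applies.
\end{proof}

Since $\cA_5$ is unirational, only $g=6$ could be added to the range of the theorem, and that would include the principal case. We do not decide that case, but the same method reaches some small non-principal polarizations.

\begin{Corollary}
The moduli space $\cA_{6,\delta}$ is of general type for $\delta=(1,1,1,1,2,2)$, $(1,1,1,1,1,5)$ and $(1,1,1,1,1,6)$.
\end{Corollary}
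\begin{proof}
The degrees are $n=4,5,6$. Cor.~\ref{cor:small} gives slopes at most $48/7$, $46/7$ and $44/7$. These are less than $7$, so Prop.~\ref{prop:crit} applies.
\end{proof}

\end{document}
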